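\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\hull}{\widehat{\omega}}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\numberwithin{equation}{section}

\title{On the controllability of the SQG, porous media\\ and Euler--Arnold equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the inviscid surface quasi-geostrophic equation is globally exactly controllable, in any time, from any nonempty open set. The same holds for its generalizations with singular velocity, for the incompressible porous media equation, and for Euler--Arnold equations such as EPDiff and Euler-$\alpha$. These results follow from an exact description of the states reachable from rest for transport equations with a pseudodifferential velocity law. No unique continuation property is used, and the interaction may have arbitrarily short range.
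\end{abstract}

\section{Introduction and main results}

Many models of fluid mechanics describe a quantity $\theta$ carried by a velocity field which depends on $\theta$ in a linear and nonlocal way. On a connected Riemannian manifold $M$ of dimension $d$, without boundary, they take the form
\begin{equation}\label{main}
\partial_t\theta+\Lie_u\theta=h,\qquad u=A\theta .
\end{equation}
Here $\theta$ is a function or a tensor field, and $\Lie_u$ is the Lie derivative, so that $\Lie_u\theta=u\cdot\nabla\theta$ for functions. The source $h$ is a control, supported in a given open set $\omega\subset M$. Given a time $T>0$ and two states $\theta_0$, $\theta_1$ of arbitrary size, we look for $h$ such that \eqref{main} has a classical solution with
\begin{equation}\label{ends}
\theta(0)=\theta_0,\qquad \theta(T)=\theta_1 .
\end{equation}

For the incompressible Euler equation with boundary control, this problem was solved by Coron \cite{C96} in dimension two and by Glass \cite{G00} in dimension three; see \cite{KNRT} for interior controls on $\T^2$. They use Coron's return method \cite{C07}: a strong potential flow sweeps all the particles through the control zone. The method has been applied to the Vlasov--Poisson system \cite{G03,GHK}, to ideal magnetohydrodynamics (see \cite{R} and its references), and in dimension one to the Camassa--Holm \cite{G08} and Burgers-$\alpha$ \cite{AFS} equations. The closest result for another active scalar is that of Mecherbet and Sueur \cite[Theorem 2.5]{MS}. They control the transport--Stokes system on $\R^3$ between compactly supported states, using both a source in the transport equation and a force in the Stokes equation.

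To our knowledge, exact controllability was not known, even for small data, for the inviscid surface quasi-geostrophic (SQG) equation \cite{CMT}, for the incompressible porous media (IPM) equation, or for the EPDiff and Euler-$\alpha$ equations \cite{HMR} in dimension $d\geq 2$. We treat all of them by one argument. It also covers two situations that are outside the scope of the usual construction:
\begin{itemize}
\item the velocity is less regular than $\theta$, so that a fixed point scheme based on linear transport loses derivatives;
\item a source in $\omega$ induces no velocity far from $\omega$, so that no solution supported in $\omega$ can sweep the domain.
\end{itemize}

For most of these equations the Cauchy theory is only local in time. For the singular SQG equations it is due to Chae, Constantin, C\'ordoba, Gancedo and Wu \cite{CCCGW}. For IPM, blow-up from smooth data was obtained with a source in \cite{CM}, and without a source in the recent preprints \cite{D,Z}. The existence of the controlled solution up to time $T$ is therefore part of what has to be proved.

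Throughout the paper, $k_0$ is the smallest integer larger than $d/2+2$, and $k\geq k_0$ is an integer or $\infty$. A \emph{control} is an element of $L^\infty(0,T;H^{k-1})$ supported in a fixed compact subset of $\omega$. A \emph{solution} is an element of $L^\infty(0,T;H^k)\cap\mathrm{Lip}([0,T];H^{k-1})$ supported in a fixed compact subset of $M$. Solutions are determined by $\theta_0$ and $h$ (Section \ref{ss:cauchy}). For $k=\infty$, our solutions and controls are smooth in space and piecewise smooth in time.

\subsection{Results for the classical models}

The generalized SQG equations are
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=h,\qquad u=\nabla^\perp(-\Delta)^{\frac\beta2-1}\theta,\qquad 0\leq\beta<2 .
\end{equation}
The SQG equation is the case $\beta=1$, and $1<\beta<2$ is the singular range. We take for $M$ a closed oriented surface (negative powers of $-\Delta$ being zero on constants), the plane, or a smooth bounded open planar domain with the Dirichlet Laplacian. The IPM equation, on $M=\T^d$ or $\R^d$ with $d\geq2$, is
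\begin{equation}\label{ipm}
\partial_t\theta+u\cdot\nabla\theta=h,\qquad u=-\mathbb{P}(\theta e_d),
\end{equation}
where $\mathbb P$ is the Leray projector.

\begin{thm}[Active scalars]\label{t:scalar}
Consider \eqref{sqg} or \eqref{ipm}. Let $\omega\subset M$ be open and nonempty, let $T>0$, and let $\theta_0,\theta_1\in H^k$ have compact support in $M$. There is a control for which the solution starting from $\theta_0$ exists on $[0,T]$ and satisfies $\theta(T)=\theta_1$.
\end{thm}

On a closed manifold the support condition is void. In the other cases it is natural, since a particle which never meets the control keeps its value of $\theta$.

Now let $M$ be closed, $d\geq2$, and let $-\Delta\geq0$ be the Hodge Laplacian. Set $m=(1-\Delta)^ru^\flat$. The forced geodesic equations of the right-invariant $H^r$ metric, on all diffeomorphisms and on the volume-preserving ones, are respectively
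\begin{gather}
\partial_tm+\Lie_um+(\dive u)\,m=h,\label{epdiff}\\
\partial_tm+\Lie_um+dp=h,\qquad \dive u=0.\label{ealpha}
\end{gather}
The first is EPDiff; for $r=1$ it is the multidimensional Camassa--Holm equation. The second is the Euler equation for $r=0$ and the Euler-$\alpha$ equation for $r=1$.

\begin{thm}[Euler--Arnold equations]\label{t:arnold}
Consider \eqref{epdiff} with $r\geq1/2$, or \eqref{ealpha} with $r\geq0$. Let $\omega$ be open and nonempty, let $T>0$, and let $u_0,u_1$ be smooth vector fields, divergence free in the second case. There are a control and a solution with $u(0)=u_0$ and $u(T)=u_1$.
\end{thm}

\subsection{Results for a general velocity law}

We no longer assume $M$ compact or complete, and we allow $d\geq1$. Let $E$ be a bundle of real tensors or tensor densities of a fixed type. Let $A:C_c^\infty(M;E)\to C^\infty(M;TM)$ be a real pseudodifferential operator, not necessarily properly supported. We write $\Psi^\mu$ for the operators with local symbols in $S^\mu_{1,0}$ and kernel smooth off the diagonal. We make two assumptions.

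\begin{itemize}
\item[\textbf{(A1)}] \textbf{Order.} One of the following holds.
\begin{itemize}
\item[(a)] $\theta$ is a scalar function, $A\in\Psi^1$, and the real part of the symbol of $A$ belongs to $S^0_{1,0}$. (Every $A\in\Psi^0$ qualifies.)
\item[(b)] $E$ is arbitrary and $A\in\Psi^{-1}$.
\item[(c)] $\theta$ is a one-form and $A\theta=A_0\theta+A_1d\theta$, with $A_0,A_1\in\Psi^{-1}$.
\end{itemize}
\item[\textbf{(A2)}] \textbf{Completeness.} For every $\theta\in C_c^\infty(\R\times M;E)$, the vector field $A\theta(t)$ has a global flow on $M$. This is automatic if $M$ is closed.
\end{itemize}
We write $\HH^s=H^s$ in cases (a) and (b), and $\HH^s=\{\theta\in H^s:d\theta\in H^s\}$ in case (c). The norm is denoted by $\|\cdot\|_s$. In case (c), solutions and controls are defined with $\HH^s$ in place of $H^s$.

Call an open set $O\subset M$ \emph{invariant} if, for every $g\in C_c^\infty(O;E)$, the flow of $Ag$ maps $O$ onto itself. The interior of any intersection of invariant sets is invariant. Hence there is a smallest invariant open set containing $\omega$. We denote it by $\hull$.

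\begin{thm}[Reachable states]\label{t:main}
Assume (A1) and (A2), and let $T>0$.
\begin{enumerate}
\item[(i)] Let $\theta_0,\theta_1\in\HH^k$ be supported in a compact set $K\subset\hull$. There are a control and a solution of \eqref{main}--\eqref{ends}. If $k<\infty$, they can be chosen so that
\begin{equation}\label{cost}
\sup_{[0,T]}\|\theta\|_k+\int_0^T\|h\|_{k-1}\,dt\leq C(A,\omega,K,k)\Big(\|\theta_0\|_k+\|\theta_1\|_k+\frac1T\Big).
\end{equation}
\item[(ii)] Whatever the control, a solution whose support lies in $\hull$ at one time has its support in $\hull$ at all times.
\end{enumerate}
Thus the states reachable from $0$ in time $T$ are exactly the elements of $\HH^k$ with compact support in $\hull$. Global exact controllability holds if and only if $\hull=M$.
\end{thm}

The last condition can be checked on the principal symbol.

\begin{thm}[Singular kernels]\label{t:symbol}
Let $d\geq2$. Assume (A1), (A2), and that $A$ is classical of order $\mu$, with a principal symbol $a_\mu(x,\xi)$ which is even or odd in $\xi$. Assume that
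\begin{equation}\label{nonlocal}
\text{for all $x\in M$ and $n\in T_x^*M\setminus\{0\}$, the map $\xi\mapsto n\cdot a_\mu(x,\xi)$ is not a polynomial.}
\end{equation}
Then $\hull=M$ for every nonempty open set $\omega$.
\end{thm}

\noindent\textbf{Examples.}
\begin{enumerate}
\item On $\T^2$, multiply the kernel of the SQG law by a smooth cutoff which equals $1$ near the origin and is supported in a ball of radius $\eps$. A source in $\omega$ then induces no velocity at distance larger than $\eps$. The principal symbol is unchanged, so the equation is still controllable from every nonempty open set.
\item If instead the kernel vanishes for $\mathrm{dist}(x,y)<\eps$, every ball of diameter less than $\eps$ is invariant. The equation is not controllable from such a ball.
\item Let $A=a(D)$ be a homogeneous multiplier on $\R^d$. If $n\cdot a$ is a polynomial for some $n\neq0$, then $n\cdot Ag$ vanishes outside $\supp g$, and the half-space $\{n\cdot x>0\}$ is invariant. So for even or odd homogeneous multipliers satisfying (A1) and (A2), with $d\geq2$, condition \eqref{nonlocal} is necessary and sufficient for controllability from every nonempty open set.
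\end{enumerate}

\subsection{Organization of the paper}

Section \ref{s:strategy} describes the obstructions, proves Theorem \ref{t:main}(ii), and outlines the construction. Section \ref{s:steps} introduces the elementary controls from which all the others are built. The reference solution is constructed in Section \ref{s:reference}, where Theorem \ref{t:main}(i) is proved. Theorems \ref{t:symbol}, \ref{t:scalar} and \ref{t:arnold} are proved in Section \ref{s:singular}.

\section{Strategy of the proofs}\label{s:strategy}

\subsection{Notations}

We fix a real number $\sigma$ with $d/2+2<\sigma<k_0$. By interpolation, solutions are continuous in time with values in $\HH^\sigma$. Since $A\in\Psi^1$ in all three cases, their velocities are continuous in time with values in $C^1_{\rm loc}$. The push-forward by a diffeomorphism $X$ is written $X_*$. If $X_t$ is the flow of $u$, the solution of $\partial_t\varphi+\Lie_u\varphi=0$ is $\varphi(t)=(X_t)_*\varphi(0)$. A \emph{free} solution is a solution of \eqref{main} with $h=0$.

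\subsection{Obstructions to controllability}

The linearization of \eqref{main} at $0$ is $\partial_t\theta=h$, which does nothing outside $\omega$. The nonlinear term can enlarge the region of influence, but only up to $\hull$. To see this we use an infinitesimal form of invariance.

Let $O$ be open and $x\in\partial O$. A covector $n\neq0$ is an \emph{inner conormal} at $x$ if there is a smooth function $\psi$ near $x$ with $\psi(x)=0$, $d\psi(x)=n$ and $\{\psi>0\}\subset O$. A vector field $v$ is \emph{tangent to} $\partial O$ if $n\cdot v(x)=0$ for all such pairs $(x,n)$. The following lemma goes back to Bony \cite{B}.

\begin{lem}\label{l:bony}
Let $O\subset M$ be open.
\begin{enumerate}
\item[(i)] If $O\neq\emptyset$ and $O\neq M$, there is an inner conormal at some point of $\partial O$.
\item[(ii)] If $v\in C([0,T];C^1_{\rm loc})$ has a global flow and is tangent to $\partial O$ at all times, its flow maps $O$ onto itself.
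\item[(iii)] $O$ is invariant if and only if $Ag$ is tangent to $\partial O$ for all $g\in C_c^\infty(O;E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in a chart around a point of $\partial O$. For $y\in O$ close to that point, let $x$ be a nearest point of $M\setminus O$. Then $y-x$ is an inner conormal at $x$. Since $M$ is connected, this gives (i).

Along an integral curve $y(t)$ of $v$, the function $\delta(t)=\mathrm{dist}(y(t),M\setminus O)$ is Lipschitz. Where it is positive and differentiable,
\[
\delta\delta'=(y-x)\cdot v(t,y)=(y-x)\cdot\big(v(t,y)-v(t,x)\big),
\]
so $|\delta'|\leq C\delta$. An integral curve can therefore neither enter nor leave $O$. This proves (ii) and one implication in (iii).

Conversely, suppose that the flow of $Ag$ preserves $O$, and let $n=d\psi(x)$ be an inner conormal. Along the integral curve through $x$ we have $\psi\leq0$, with equality at $x$. Hence $n\cdot Ag(x)=0$.
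\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
By time reversal (Section \ref{ss:scaling}) it is enough to argue forward from $t=0$. Let $\supp\theta(0)\subset\hull$, and let $h$ be supported in the compact set $C\subset\omega$. Take $\zeta\in C_c^\infty(M)$ equal to $1$ near all the sets $\supp\theta(t)$. Then $\partial_t\theta+\Lie_v\theta=h$ with $v=\zeta A\theta$. If $X_{t,s}$ is the flow of $v$, integration along characteristics gives
\[
\supp\theta(t)\subset\Sigma_t:=X_{t,0}(\supp\theta(0))\cup\bigcup_{0\leq s\leq t}X_{t,s}(C).
\]
By compactness, the set of times $t$ with $\Sigma_t\not\subset\hull$ is closed. Suppose that it has a least element $t_*$; then $t_*>0$. For $t<t_*$, the state $\theta(t)$ is an $H^{k_0}$ limit of smooth sections supported in a fixed compact subset of $\hull$. So $v(t)$ is tangent to $\partial\hull$, and by continuity so is $v(t_*)$. Lemma \ref{l:bony}(ii) gives $\Sigma_{t_*}\subset\hull$, a contradiction.
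\end{proof}

\subsection{Scaling properties}\label{ss:scaling}

If $(\theta,h)$ solves \eqref{main} and $\lambda\neq0$, then so does
\begin{equation}\label{scaling}
\big(\lambda\theta(\lambda t),\ \lambda^2h(\lambda t)\big).
\end{equation}
The value $\lambda=-1$ reverses time and reduces \eqref{ends} to the case $\theta_1=0$. Large values of $\lambda$ turn small data and long times into large data and short times. As for the Euler equation \cite{C96,G00}, it is thus enough to bring small data supported in $K$ to zero, in a time which may depend on $K$.

\subsection{The return method and virtual control zones}

We look for a reference solution, going from $0$ to $0$, along which every small perturbation supported in $K$ is erased. As in \cite{G03,GHK}, erasing is done by multiplying the transported quantity by a cutoff in the control zone. We do this in finitely many successive steps; a piece by piece removal is also used in \cite{R}. The cutoff is placed inside the velocity law, where it preserves the cancellation used in \cite{CCCGW}. This is why no derivative is lost.

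The reference solution is not explicit, and in general it cannot be supported in $\omega$. We obtain it by saturation, in the spirit of \cite{JK,AS,GHM}. Such arguments normally give approximate controllability. To get an exact result, we attach to each state a compact set containing its support, and we include this set in the notion of approximation. The zero state, with the empty set attached, is then an isolated point.

Say informally that $O$ is a virtual control zone if every modification of the state inside $O$ can be approximated in this sense. We show that these zones spread. One places a large auxiliary state in $O$, which displaces everything else along its flow. One then acts in $O$, and finally undoes the displacement with the time-reversed auxiliary state. The net effect is an action in a displaced copy of $O$. It follows that the largest virtual control zone is invariant, and so contains $\hull$.

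\section{Elementary controls}\label{s:steps}

Given a smooth real function $\rho(t,x)$ and a smooth compactly supported section $\gamma(t,x)$, we study
\begin{equation}\label{aux}
\partial_t\varphi+\Lie_u\varphi=0,\qquad u=A(\rho\varphi+\gamma).
\end{equation}
If $\varphi$ is a solution, then $\theta=\rho\varphi+\gamma$ solves \eqref{main} with
\begin{equation}\label{control}
h=(\partial_t\rho+u\cdot\nabla\rho)\,\varphi+\partial_t\gamma+\Lie_u\gamma .
\end{equation}

\noindent\textbf{Reduction to a closed manifold.} Let $V$ be a relatively compact open subset of $M$. A neighbourhood of $\overline V$ embeds isometrically in a closed manifold $N$, for instance the double of a larger smooth compact domain. Replace $A$ by $\zeta A\zeta$, where $\zeta$ is supported in that neighbourhood and equals $1$ near $\overline V$. In case (c), do this to $A_0$ and $A_1$. The new operator satisfies (A1) on $N$. For sections supported in $V$, neither the equations nor the velocity in $V$ are changed.

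\subsection{Energy estimates}

On $N$ we define the Sobolev inner products $\langle\cdot,\cdot\rangle_s$ by powers of $1-\Delta$. We use the connection Laplacian in cases (a) and (b), and the Hodge Laplacian in case (c).

\begin{lem}\label{l:energy}
Let $l\geq k_0$ be an integer. Let $\varphi,\varphi'$ be smooth sections on $N$, and let $u,u'$ be the velocities given by \eqref{aux} at some fixed time. Then
\begin{align}
\|\Lie_u\varphi\|_{l-1}&\leq C_l\,(1+\|\varphi\|_\sigma)\,\|\varphi\|_l,\label{e0}\\
|\langle\Lie_u\varphi,\varphi\rangle_l|&\leq C_l\,(1+\|\varphi\|_\sigma)\,\|\varphi\|_l^2,\label{e1}\\
|\langle\Lie_u\varphi-\Lie_{u'}\varphi',\varphi-\varphi'\rangle_0|&\leq C\,(1+\|\varphi\|_\sigma+\|\varphi'\|_\sigma)\,\|\varphi-\varphi'\|_0^2.\label{e2}
\end{align}
The constants depend on $\rho$ and $\gamma$ only through bounds on finitely many space derivatives.
\end{lem}

\begin{proof}
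We use the embeddings
\[
\|\varphi\|_{C^2}\leq C\|\varphi\|_\sigma\leq C\|\varphi\|_l,\qquad \|u\|_{C^1}\leq C(1+\|\varphi\|_\sigma),
\]
and Moser's inequality: for $i+j\leq q$,
\begin{equation}\label{moser}
\big\|\,|\nabla^if|\,|\nabla^jf'|\,\big\|_{L^2}\leq C\big(\|f\|_{L^\infty}\|f'\|_{H^q}+\|f\|_{H^q}\|f'\|_{L^\infty}\big).
\end{equation}

\noindent\textbf{1.} \emph{Preliminaries for cases (a) and (b).} In case (a) we have $\|u\|_{H^{l-1}}\leq C(1+\|\varphi\|_l)$. In case (b) the same bound holds for $\|u\|_{H^{l+1}}$, and $\Lie_u\varphi-\nabla_u\varphi$ is pointwise bilinear in $(\nabla u,\varphi)$. In both cases \eqref{e0} follows from \eqref{moser}.

Using local orthonormal frames and a partition of unity, choose finitely many vector fields $Z_i$ such that $v=\sum_i\langle v,Z_i\rangle Z_i$ for every tangent vector $v$. Let $D$ range over the operators $\nabla_{Z_{i_1}}\cdots\nabla_{Z_{i_l}}$. Then $(1-\Delta)^l-\sum_DD^*D$ has order at most $2l-1$. In view of \eqref{e0}, to prove \eqref{e1} it suffices to bound $\langle D\Lie_u\varphi,D\varphi\rangle_{L^2}$. We also note that
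\begin{equation}\label{ibp}
|\langle\nabla_uw,w\rangle_{L^2}|\leq C\|u\|_{C^1}\|w\|_{L^2}^2 .
\end{equation}

\noindent\textbf{2.} \emph{Case (a).} We have $\langle u,Z_i\rangle=P_i\varphi+c_i$, where $P_i\varphi=\langle A(\rho\varphi),Z_i\rangle$ and $c_i=\langle A\gamma,Z_i\rangle$. Since $\rho$ is real, $P_i\in\Psi^1$ and $P_i+P_i^*\in\Psi^0$. The Calder\'on--Coifman--Meyer theorem \cite{CoM} states that $\|[b,P]\|_{L^2\to L^2}\leq C\|b\|_{C^1}$ for $P\in\Psi^1$ and any function $b\in C^1$. Therefore
\begin{equation}\label{skew}
2\,|\langle bP_iw,w\rangle_{L^2}|=\big|\big\langle[b,P_i]w+(P_i+P_i^*)(bw),w\big\rangle_{L^2}\big|\leq C\|b\|_{C^1}\|w\|_{L^2}^2 .
\end{equation}
By Leibniz's rule,
\[
D(u\cdot\nabla\varphi)=u\cdot\nabla D\varphi+\sum_i(Z_i\varphi)\,P_iD\varphi+R .
\]
The remainder $R$ contains two kinds of terms. The first are $(Z_i\varphi)([D,P_i]\varphi+Dc_i)$, where $[D,P_i]\in\Psi^l$. The second are products of $\nabla^pu$ and $\nabla^q\varphi$, with smooth coefficients, where $p\leq l-1$, $1\leq q\leq l$ and $p+q\leq l+1$. If $p=0$ or $q=1$ we estimate them directly. Otherwise we apply \eqref{moser} to $\nabla u$ and $\nabla^2\varphi$ in $H^{l-2}$. This gives
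\[
\|R\|_{L^2}\leq C\big(\|u\|_{C^1}\|\varphi\|_l+(1+\|\varphi\|_l)\|\varphi\|_{C^2}\big)\leq C(1+\|\varphi\|_\sigma)\|\varphi\|_l .
\]
Now \eqref{ibp} and \eqref{skew}, with $w=D\varphi$ and $b=Z_i\varphi$, give \eqref{e1}. For $w=\varphi-\varphi'$ we have
\[
u\cdot\nabla\varphi-u'\cdot\nabla\varphi'=u\cdot\nabla w+\sum_i(Z_i\varphi')P_iw,
\]
and the same two inequalities give \eqref{e2}.

\medskip
\noindent\textbf{3.} \emph{Case (b).} By \eqref{moser},
\[
\|D\Lie_u\varphi-\nabla_uD\varphi\|_{L^2}\leq C\big(\|u\|_{C^1}\|\varphi\|_l+\|u\|_{H^{l+1}}\|\varphi\|_{C^1}\big),
\]
which with \eqref{ibp} gives \eqref{e1}. The difference in \eqref{e2} is $\Lie_uw+\Lie_{A(\rho w)}\varphi'$. Its last term is bounded in $L^2$ by $C\|A(\rho w)\|_{H^1}\|\varphi'\|_{C^1}\leq C\|w\|_0\|\varphi'\|_\sigma$, and \eqref{e2} follows.

\medskip
\noindent\textbf{4.} \emph{Case (c).} Let $\Phi=(\varphi,d\varphi)$. Since $d$ commutes with $\Lie_u$, we have $(\Lie_u\varphi,d\Lie_u\varphi)=\Lie_u\Phi$. Moreover
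\[
u-A\gamma=A_0(\rho\varphi)+A_1(\rho\,d\varphi+d\rho\wedge\varphi)
\]
is an operator of order $-1$ applied to $\Phi$. The computations of case (b), applied to $\Phi$, give the three estimates.
\end{proof}

\subsection{Existence and uniqueness}\label{ss:cauchy}

Estimate \eqref{e2} extends by continuity to $\varphi,\varphi'\in\HH^{k_0}$. With Gronwall's lemma, it gives uniqueness for \eqref{aux}. Taking $\rho=1$ and $\gamma=0$, it also gives uniqueness for \eqref{main} with a prescribed control. On $M$, one chooses $V$ containing the supports of both solutions.

\begin{prop}\label{p:cauchy}
Consider \eqref{aux} on $[0,\tau]\times N$, with $\varphi(0)\in\HH^{k_0}$. There is a unique solution on $[0,\min(\tau,t_0)]$, where $t_0>0$ depends only on bounds for $\|\varphi(0)\|_{k_0}$ and for the space derivatives of $\rho$ and $\gamma$. It extends as long as $\|\varphi\|_\sigma$ stays bounded, and for every integer $l\geq k_0$,
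\begin{equation}\label{persist}
\|\varphi(t)\|_l\leq\|\varphi(0)\|_l\,\exp\Big(C_l\int_0^t(1+\|\varphi\|_\sigma)\,ds\Big).
\end{equation}
In particular, smooth data give solutions which are smooth in $(t,x)$.
\end{prop}

\begin{proof}
Let $\Pi_j$ be the spectral projector of $-\Delta$ on $[0,j]$. It is orthogonal for every $\langle\cdot,\cdot\rangle_l$; in case (c) this holds because it commutes with $d$. Solve the finite-dimensional system
\[
\partial_t\varphi_j+\Pi_j\Lie_{u_j}\varphi_j=0,\qquad u_j=A(\rho\varphi_j+\gamma),\qquad\varphi_j(0)=\Pi_j\varphi(0).
\]
By \eqref{e1}, the $\varphi_j$ are bounded in $\HH^{k_0}$ on an interval of the stated length, and they satisfy \eqref{persist}. By \eqref{e0}, their time derivatives are bounded in $\HH^{k_0-1}$. By Ascoli's theorem, a subsequence converges in $\HH^\sigma$, uniformly in time. The limit is a solution and satisfies \eqref{persist}. The continuation statement follows by restarting and using uniqueness.
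\end{proof}

\subsection{Marked states and steps}

We return to $M$. A \emph{marked state} is a pair $p=(\theta,K)$, where $\theta\in\HH^{k_0}$ and $K$ is a compact set containing $\supp\theta$. The set $K$ may be empty. For an integer $l\geq k_0$, we write $(\theta_j,K_j)\to_l(\theta,K)$ if
\begin{itemize}
\item every open set containing $K$ contains $K_j$ for large $j$;
\item $\theta_j$ is bounded in $\HH^l$ and $\|\theta_j-\theta\|_0\to0$.
\end{itemize}
Let $\XX$ be the set of marked states with $\theta$ smooth. We give it the topology generated by the sets
\[
\{(\theta',K')\in\XX:\ \|\theta'-\theta\|_l<\eps,\ K'\subset W\},
\]
where $\theta\in C_c^\infty$, $l$ is an integer, $\eps>0$ and $W\subset M$ is open. This topology is first countable, though not Hausdorff. By interpolation, $p_j\to p$ in $\XX$ if and only if $p_j\to_lp$ for every $l$. Taking $W=\emptyset$ gives the following fact, which is the source of exactness:
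\begin{equation}\label{isolated}
\text{if $p_j\to_l(0,\emptyset)$, then $p_j=(0,\emptyset)$ for large $j$.}
\end{equation}

For $\chi\in C_c^\infty(M;\R)$ and $g\in C_c^\infty(M;E)$, define the \emph{jump}
\[
J_{\chi,g}(\theta,K)=\Big((1-\chi)\theta+g,\ \big(K\cap\supp(1-\chi)\big)\cup\supp g\Big).
\]
A \emph{step} is a triple $S=(\tau,\chi,g)$, with $\tau>0$ and with $\chi$ and $g$ compactly supported in $\omega$. To it we associate equation \eqref{aux} on $[0,\tau]$, with
\[
\rho(t)=1-\frac t\tau\,\chi,\qquad\gamma(t)=\frac t\tau\,g .
\]
We say that $S$ \emph{applies} to $p=(\theta,K)$ if the solution with $\varphi(0)=\theta$ exists on $[0,\tau]$, and the flow $X_t$ of its velocity is defined on $K$ up to time $\tau$. We then set
\[
Sp=J_{\chi,g}\big(\varphi(\tau),X_\tau(K)\big).
\]
This is again a marked state. The section $\rho\varphi+\gamma$ solves \eqref{main} and joins the first component of $p$ to that of $Sp$. Its control \eqref{control} is supported in $\supp\chi\cup\supp g\subset\omega$. If $\varphi$ is bounded in $\HH^l$, the control is bounded in $\HH^{l-1}$.

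A \emph{program} is a finite, possibly empty, sequence of steps applied one after the other. It produces a solution of \eqref{main} by concatenation.

\begin{lem}[Stability]\label{l:stable}
Suppose that a program $S$ applies to $p\in\XX$, and that $p_j\to_lp$. Then $S$ applies to $p_j$ for large $j$, and $Sp_j\to_lSp$. On each step, the corresponding solutions $\varphi_j$ of \eqref{aux} are bounded in $\HH^l$ and converge in $\HH^0$, uniformly in time.
\end{lem}

\begin{proof}
It suffices to treat one step $(\tau,\chi,g)$. Let $\varphi$ and $X_t$ be the solution and the flow associated with $p=(\theta,K)$, and write $p_j=(\theta_j,K_j)$. Choose $V$ containing $\supp\chi$, $\supp g$ and all the sets $X_t(K)$. Solve \eqref{aux} on $N$ with data $\theta_j$.

Let $R=1+\sup_t\|\varphi\|_\sigma$. As long as $\|\varphi_j\|_\sigma\leq R$, estimates \eqref{persist} and \eqref{e2} give
\[
\|\varphi_j\|_l\leq C,\qquad\|\varphi_j-\varphi\|_0\leq C\|\theta_j-\theta\|_0 .
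\]
Since $\sigma<l$, interpolation shows that $\|\varphi_j-\varphi\|_\sigma\to0$ uniformly on that interval. By continuity in time, for large $j$ the value $R$ is never reached, and $\varphi_j$ exists on $[0,\tau]$.

The velocities converge in $C([0,\tau];C^1(N))$, so their flows $X^j_t$ converge uniformly. Hence $X^j_t(K_j)\subset V$ for large $j$ and all $t$. So $\varphi_j$ is a solution on $M$, and the step applies to $p_j$.

Finally, let $W$ be an open set containing the second component of $Sp$. Then $X_\tau(K)$ lies in the open set $W\cup(M\setminus\supp(1-\chi))$, and so does $X^j_\tau(K_j)$ for large $j$. As $\supp g\subset W$, the second component of $Sp_j$ lies in $W$.
\end{proof}

If $p_j\to p$ in $\XX$, this proof also shows that the flows converge in $C^\infty(N)$.

\begin{lem}[Short steps]\label{l:short}
Let $p\in\XX$, and let $\chi,g$ be smooth and compactly supported in $\omega$. The step $S_\tau=(\tau,\chi,g)$ applies to $p$ for small $\tau$, and $S_\tau p\to J_{\chi,g}\,p$ in $\XX$ as $\tau\to0$.
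\end{lem}

\begin{proof}
Write $p=(\theta,K)$ and take $V\supset K\cup\supp\chi\cup\supp g$. The space derivatives of $\rho$ and $\gamma$ are bounded independently of $\tau$. By Proposition \ref{p:cauchy}, for small $\tau$ the solution on $N$ exists on $[0,\tau]$ and is bounded in every $\HH^l$, uniformly in $\tau$. Hence $\|\varphi(\tau)-\theta\|_l=O(\tau)$ for every $l$, and the flow moves points by $O(\tau)$. In particular $X_t(K)\subset V$. The second components converge by the last argument of the previous proof.
\end{proof}

\section{The case of a general velocity law}\label{s:reference}

\subsection{Virtual control zones}

For $p,q\in\XX$, write $p\reach q$ if $q$ lies in the closure of the set of all $Sp$, where $S$ is a program which applies to $p$.

\begin{lem}\label{l:rules}
The relation $\reach$ has the following properties.
\begin{enumerate}
\item[(i)] It is transitive, and $\{q:p\reach q\}$ is closed.
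\item[(ii)] If $K\subset K'$, then $(\theta,K)\reach(\theta,K')$.
\item[(iii)] If $(\theta,K)\reach(\theta',K')$ and $\lambda>0$, then $(\lambda\theta,K)\reach(\lambda\theta',K')$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Closedness holds by definition. Let $p\reach q\reach q'$, and let $U$ be an open neighbourhood of $q'$. Choose a program $S$ with $Sq\in U$, and programs $S_j$ with $S_jp\to q$. By Lemma \ref{l:stable}, $SS_jp\in U$ for large $j$.

(ii) Every neighbourhood of $(\theta,K')$ contains $(\theta,K)$, so the empty program suffices.

(iii) Replace each step $(\tau,\chi,g)$ by $(\tau/\lambda,\chi,\lambda g)$. Then $\varphi(t)$ is replaced by $\lambda\varphi(\lambda t)$, and the final flow map of each step is unchanged.
\end{proof}

Two marked states $(\theta,K)$ and $(\theta',K')$ \emph{agree outside} $C$ if $\theta=\theta'$ on $M\setminus C$ and $K\setminus C=K'\setminus C$. An open set $O$ is a \emph{virtual control zone} if $p\reach q$ whenever $p,q\in\XX$ agree outside a compact subset of $O$. Open subsets of a virtual control zone are virtual control zones.

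\begin{lem}\label{l:union}
The set $\omega$ is a virtual control zone. So is any union of virtual control zones.
\end{lem}

\begin{proof}
Let $(O_i)$ be a family of open sets with the following property: $p\reach J_{\chi,g}\,p$ for all $p\in\XX$, whenever $\chi$ and $g$ are compactly supported in the same $O_i$. The family $\{\omega\}$ has this property by Lemma \ref{l:short}. Any family of virtual control zones has it too, since $p$ and $J_{\chi,g}\,p$ agree outside $\supp\chi\cup\supp g$. We show that $\bigcup_iO_i$ is a virtual control zone.

Let $(\theta,K)$ and $(\theta',K')$ agree outside a compact set $C\subset\bigcup_iO_i$. Choose $\chi_1,\dots,\chi_\nu$, each compactly supported in some $O_i$, such that the interiors of the sets $\{\chi_j=1\}$ cover $C$. Apply to $(\theta,K)$ the jumps $J_{\chi_j,\chi_j\theta'}$, for $j=1,\dots,\nu$. The result $(\theta'',K'')$ satisfies
\[
\theta''-\theta'=(\theta-\theta')\prod_j(1-\chi_j)=0,\qquad K''\subset(K\setminus C)\cup\supp\theta'\subset K'.
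\]
We conclude by Lemma \ref{l:rules}(i) and (ii).
\end{proof}

\subsection{Design of the reference solution}

A diffeomorphism $Y$ of $M$ acts on $\XX$ by $Y_*(\theta,K)=(Y_*\theta,Y(K))$. The next lemma shows that a virtual control zone can displace an arbitrary state.

\begin{lem}\label{l:move}
Let $O$ be a virtual control zone. Let $\eta$ be a smooth free solution on $[0,\tau]$ such that $\eta(0)$ and $\eta(\tau)$ have their supports in $O$. Let $Y_t$ be the flow of $A\eta$. Then, for every $p\in\XX$,
\[
p\reach(Y_\tau)_*p\qquad\text{and}\qquad p\reach(Y_\tau^{-1})_*p .
\]
Consequently $Y_\tau^{-1}(O)$ is a virtual control zone.
\end{lem}

\begin{proof}
All the flows below are global, by (A2). Write $p=(\theta,K)$ and $\Gamma=\supp\eta(0)$, and let $\eps>0$.

\medskip
\noindent\textbf{1.} Since $\Gamma$ is a compact subset of $O$,
\[
(\eps\theta,K)\reach p_\eps:=(\eps\theta+\eta(0),\,K\cup\Gamma).
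\]
The step $(\tau,0,0)$ applies to $p_0$, and $p_\eps\to p_0$ in $\XX$. By Lemma \ref{l:stable} it applies to $p_\eps$ for small $\eps$. Let $X^\eps$ be its flow map at time $\tau$. Since the push-forward is linear, the step leads to
\[
\big(\eps X^\eps_*\theta+X^\eps_*\eta(0),\ X^\eps(K)\cup X^\eps(\Gamma)\big).
\]
This marked state agrees with $(\eps X^\eps_*\theta,X^\eps(K))$ outside $X^\eps(\Gamma)$. As $\eps\to0$, we have $X^\eps\to Y_\tau$ in $C^\infty$ near $K\cup\Gamma$. Moreover $Y_\tau(\Gamma)=\supp\eta(\tau)\subset O$. So for small $\eps$ the set $X^\eps(\Gamma)$ is a compact subset of $O$, and transitivity gives
\[
(\eps\theta,K)\reach(\eps X^\eps_*\theta,X^\eps(K)).
\]
By Lemma \ref{l:rules}(iii), $p\reach X^\eps_*p$. Letting $\eps\to0$ and using closedness, we get $p\reach(Y_\tau)_*p$.

\medskip
\noindent\textbf{2.} The free solution $-\eta(\tau-t)$ satisfies the same assumptions. Its flow is $Y_{\tau-t}\circ Y_\tau^{-1}$. So the first part gives $p\reach(Y_\tau^{-1})_*p$ for every $p$.

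\medskip
\noindent\textbf{3.} Let $p$ and $q$ agree outside a compact subset of $Y_\tau^{-1}(O)$. Then $(Y_\tau)_*p$ and $(Y_\tau)_*q$ agree outside a compact subset of $O$. Hence
\[
p\reach(Y_\tau)_*p\reach(Y_\tau)_*q\reach q.\qedhere
\]
\end{proof}

\begin{prop}\label{p:reference}
The set $\hull$ is a virtual control zone. For every compact set $K\subset\hull$, there is a program $S$ such that $S(0,K)=(0,\emptyset)$.
\end{prop}

\begin{proof}
By Lemma \ref{l:union} there is a largest virtual control zone $O$, and it contains $\omega$. We prove that $O$ is invariant.

Let $g\in C_c^\infty(O;E)$. The free solution $\eta$ with $\eta(0)=g$ exists for a short time (Lemma \ref{l:short}, for the step $(\tau,0,0)$). Its support stays in $O$ for small times. Let $Y_t$ be its flow. By Lemma \ref{l:move} and maximality, $Y_\tau^{-1}(O)\subset O$ for all small $\tau>0$. In other words, $Y_\tau$ maps $M\setminus O$ into itself.

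Let $n=d\psi(x)$ be an inner conormal at $x\in\partial O$. Since $x\notin O$, we have $Y_\tau(x)\notin O$, so $\psi(Y_\tau(x))\leq0$ for small $\tau\geq0$. Differentiating at $\tau=0$ gives $n\cdot Ag(x)\leq0$. The same holds for $-g$. Hence $Ag$ is tangent to $\partial O$, and $O$ is invariant by Lemma \ref{l:bony}(iii).

It follows that $\hull\subset O$, which is the first claim. The marked states $(0,K)$ and $(0,\emptyset)$ agree outside $K$, so there are programs $S_j$ with $S_j(0,K)\to(0,\emptyset)$. By \eqref{isolated}, equality holds for large $j$.
\end{proof}

The solution produced by this program goes from $0$ to $0$. It is our reference solution.

\subsection{Proof of Theorem \ref{t:main}(i)}

Let $S$ be given by Proposition \ref{p:reference}, and let $T_*$ be its total duration. Assume first that $k<\infty$.

\medskip
\noindent\textbf{1.} \emph{Small data.} We claim that there are $\delta,C_*>0$ with the following property. If $\supp\vartheta\subset K$ and $\|\vartheta\|_k\leq\delta$, then $S$ applies to $(\vartheta,K)$, we have $S(\vartheta,K)=(0,\emptyset)$, and the solutions of \eqref{aux} on all the steps are bounded by $C_*$ in $\HH^k$.

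Otherwise, choose a counterexample $\vartheta_j$ for $\delta=1/j$ and $C_*=j$. Then $(\vartheta_j,K)\to_k(0,K)$. By Lemma \ref{l:stable}, the program applies for large $j$, with uniform bounds, and $S(\vartheta_j,K)\to_k(0,\emptyset)$. By \eqref{isolated}, $S(\vartheta_j,K)=(0,\emptyset)$ for large $j$. This is a contradiction.

So every such $\vartheta$ is driven exactly to $0$ in time $T_*$. The solution of \eqref{main} is uniformly bounded in $\HH^k$, and by \eqref{control} the control is uniformly bounded in $\HH^{k-1}$.

\medskip
\noindent\textbf{2.} \emph{Large data.} Let $\lambda=\|\theta_0\|_k/\delta+2(1+T_*)/T$. Apply the first part to $\vartheta=\theta_0/\lambda$, and rescale by \eqref{scaling}. The resulting solution goes from $\theta_0$ to $0$ in time $T_*/\lambda\leq T/2$. Its norm in $L^\infty\HH^k$ and the norm of its control in $L^1\HH^{k-1}$ are at most $C\lambda$. We extend both by zero up to time $T/2$.

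In the same way, construct a solution $\widetilde\theta$ on $[0,T/2]$ going from $-\theta_1$ to $0$. Set $\theta(t)=-\widetilde\theta(T-t)$ on $[T/2,T]$. This gives \eqref{ends} and \eqref{cost}.

\medskip
\noindent\textbf{3.} \emph{Smooth data.} If $k=\infty$, run the construction with $k_0$. By \eqref{persist}, the solution and the control are smooth on each of the finitely many time intervals involved. \qed

\section{The case of singular kernels}\label{s:singular}

\subsection{Proof of Theorem \ref{t:symbol}}

Suppose that $O$ is invariant, nonempty and different from $M$. By Lemma \ref{l:bony}, there is an inner conormal $n=d\psi(x)$ at some $x\in\partial O$, and
\begin{equation}\label{vanish}
n\cdot Ag(x)=0\qquad\text{for all }g\in C_c^\infty(O;E).
\end{equation}
Use a chart centred at $x$. Let $a$ be the full symbol of $A$ localized in this chart, and set $b(\xi)=n\cdot a_\mu(0,\xi)$. We show that $b$ is a polynomial, which contradicts \eqref{nonlocal}.

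Fix an integer $\nu>|\mu|$ and a multi-index $\alpha$ of length $\nu$. Let $G$ be a smooth function with values in $E_x$, compactly supported in the half-space $H=\{z:n\cdot z>0\}$. Since $\psi(z/\lambda)=n\cdot z/\lambda+O(\lambda^{-2})$, the section $g_\lambda(y)=(\partial^\alpha G)(\lambda y)$ is supported in $O$ for large $\lambda$. So \eqref{vanish} gives
\[
\int_{\R^d}\lambda^{-\mu}\,n\cdot a(0,\lambda\xi)\,\xi^\alpha\,\widehat G(\xi)\,d\xi=0 .
\]
For $\lambda\geq1$ we have $|\lambda^{-\mu}a(0,\lambda\xi)|\leq C(1+|\xi|^\mu)$. By dominated convergence,
\[
\int_{\R^d}\xi^\alpha b(\xi)\,\widehat G(\xi)\,d\xi=0 .
\]
Thus the Fourier transform $\kappa$ of the continuous homogeneous function $\xi^\alpha b(\xi)$ vanishes on $H$. It is even or odd, so it also vanishes on $-H$.

The Fourier transform of a homogeneous distribution which is smooth away from the origin is itself smooth away from the origin \cite[Theorem 7.1.18]{H}. Hence $\kappa$ is supported at the origin, and $\xi^\alpha b$ is a polynomial.

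In particular $Q_1=\xi_1^\nu b$ and $Q_2=\xi_2^\nu b$ are polynomials; here we use $d\geq2$. From $\xi_2^\nu Q_1=\xi_1^\nu Q_2$ we see that $\xi_1^\nu$ divides each component of $Q_1$. So $b$ is a polynomial. \qed

\subsection{Proof of Theorem \ref{t:scalar}}

It is enough to check the hypotheses of Theorem \ref{t:symbol} and to apply Theorem \ref{t:main}.

\medskip
\noindent\textbf{1.} \emph{The SQG family.} Let $s=1-\beta/2\in(0,1]$. We first check that $(-\Delta)^{-s}$ is a classical pseudodifferential operator with principal symbol $|\xi|^{-2s}$, and that (A2) holds.

On a closed surface, the first fact is Seeley's theorem on powers of elliptic operators \cite{S}, and (A2) is automatic.

On $\R^2$ we work directly with $A$. Its multiplier $i\xi^\perp|\xi|^{\beta-2}$ is locally integrable, so its low-frequency part is smoothing. For $\theta\in C_c^\infty$ the Fourier transform of $A\theta$ is integrable. So $A\theta$ is bounded, which gives (A2).

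On a bounded domain, write
\[
(-\Delta)^{-s}=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{t\Delta}\,dt .
\]
The part $t\geq1$ is smoothing. For $t\leq1$, the Dirichlet heat kernel differs from the Gaussian kernel by a function which is smooth on $[0,1]\times M\times M$ (recall that $M$ is open). So, up to a smoothing operator, $(-\Delta)^{-s}$ has the symbol $\Gamma(s)^{-1}\int_0^1t^{s-1}e^{-t|\xi|^2}dt$. For large $\xi$ this equals $|\xi|^{-2s}$ up to a rapidly decreasing term. If $\theta\in C_c^\infty(M)$, then $(-\Delta)^{-s}\theta$ belongs to the domain of every power of the Dirichlet Laplacian. It is therefore smooth up to the boundary and vanishes there. So $A\theta$ is smooth up to the boundary and tangent to it, which gives (A2).

In all three settings, $A$ has principal symbol $i\xi^\perp|\xi|^{\beta-2}$. It is purely imaginary and of degree $\beta-1<1$, and the remainder has order $\beta-2<0$. So (A1)(a) holds. For $n\neq0$, the function $n\cdot\xi^\perp|\xi|^{\beta-2}$ is odd, not identically zero, and homogeneous of degree less than $1$. It is not a polynomial.

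\medskip
\noindent\textbf{2.} \emph{The IPM equation.} Here $A$ is classical of order $0$, so (A1)(a) holds. On $\R^d$, (A2) follows as above from the boundedness of $A\theta$. The principal symbol is even, and
\[
n\cdot a_0(\xi)=-n_d+\frac{\xi_d\,(n\cdot\xi)}{|\xi|^2}.
\]
The last term vanishes for $\xi_d=0$, but not identically. So this function of degree $0$ is not constant, and it is not a polynomial. \qed

\begin{rem}
If $M$ is closed and $\theta_0,\theta_1$ have mean zero, the solution and the control can be taken with mean zero at all times. Fix $f\in C_c^\infty(\omega)$ with $\int f=1$. The operator $A'\theta=A(\theta-f\int\theta)$ differs from $A$ by a smoothing operator, so Theorems \ref{t:main} and \ref{t:symbol} apply to it. Let $(\theta,h)$ join $\theta_0$ to $\theta_1$ for the law $A'$, and set $c(t)=\int\theta(t)$. Then $\theta-cf$ has mean zero and joins the same states for the law $A$. Its control is $h-c'f-c\,u\cdot\nabla f$, which is supported in $\omega$. This control has mean zero because $\dive u=0$.
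\end{rem}

\subsection{Proof of Theorem \ref{t:arnold}}

We identify vectors and covectors by the metric. By \cite{S}, $(1-\Delta)^{-r}$ is classical, with principal symbol $|\xi|^{-2r}\mathrm{Id}$.

Equation \eqref{epdiff} is \eqref{main} for the one-form density $\theta=m\otimes d\mathrm{vol}$, with $A\theta=(1-\Delta)^{-r}m$. For $r\geq1/2$ we are in case (b). The function $n\cdot a_\mu=|\xi|^{-2r}n$ is even, nonzero and of negative degree. So Theorems \ref{t:symbol} and \ref{t:main} apply.

For \eqref{ealpha} we use the impulse formulation \cite{O}. Let $\theta$ be a one-form, and set
\[
A\theta=(1-\Delta)^{-r}\mathbb P\theta,\qquad\mathbb P=d^*(-\Delta)^{-1}d+\Pi,
\]
where $\Pi$ is the projector on harmonic forms. For $r\geq0$ we are in case (c). Moreover
\[
n\cdot a_\mu(x,\xi)=|\xi|^{-2r}\Big(n-\frac{(n\cdot\xi)\,\xi}{|\xi|^2}\Big).
\]
This function is even and homogeneous of nonpositive degree. It vanishes at $\xi=n$, but not identically, so it is not a polynomial. Theorems \ref{t:symbol} and \ref{t:main} give a solution $\theta$ joining the coclosed forms $(1-\Delta)^ru_0^\flat$ and $(1-\Delta)^ru_1^\flat$.

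Write the Hodge decomposition $\theta=m+dq$, with $m=\mathbb P\theta$. Then $m=(1-\Delta)^ru^\flat$ and $\dive u=0$. Since $\Lie_udq=d(u\cdot\nabla q)$, equation \eqref{ealpha} holds with $p=\partial_tq+u\cdot\nabla q$ and the same control $h$. \qed

\end{document}
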